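\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\e}{\mathrm{e}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Demixing in a binary mixture of hard cubes on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider non-overlapping cubes of two sidelengths $a\geq 2$ and $L$ at arbitrary positions in $\Z^d$, $d\geq 3$. In 1994 Dijkstra and Frenkel reported numerical evidence that this additive hard-core mixture separates into two phases in dimension three. We prove that it does when $L$ is large: if the activity of the small cubes lies between $\Theta L^{2-d}\log L$ and $1/\Theta$, with $\Theta$ a large constant, then the packing fraction of the large cubes jumps from nearly $0$ to nearly $1$ as their activity increases. Cubes can slide and have infinitely many close packings. The proof neither identifies nor expands the dense phase. It combines an entropy bound for packings, a construction that glues two arbitrary dense packings at small cost, and the convexity of the pressure.

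\medskip
\noindent\emph{Keywords}: hard-core mixtures; depletion attraction; first-order phase transition; effective activity; sliding.

\medskip
\noindent\emph{Mathematics Subject Classification}: 82B20; 82B26.
\end{abstract}

\maketitle

\section{Introduction}

Large hard particles immersed in a gas of small ones attract each other, because the small particles have more room when the large ones touch~\cite{AO}. Whether this \emph{depletion attraction} makes a mixture separate is a classical question in the theory of colloids. It is most delicate for \emph{additive} mixtures, in which each particle is a solid body and the only rule is that bodies do not overlap, see for example~\cite{BH}. Dijkstra and Frenkel~\cite{DF,DFH} simulated large and small cubes on $\Z^3$ and reported a purely entropic demixing transition. Their model has become a standard test case. Lafuente and Cuesta~\cite{LC} revisited it with density functional theory and argued that the phase rich in large cubes is ordered rather than fluid.

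To the best of our knowledge, the transition has not been proven for any pair of sidelengths. Demixing is well understood for non-additive models, where unlike particles repel more strongly than like ones~\cite{LG,RuelleWR,FL,GZ}. For additive mixtures at high activity, Pirogov--Sinai theory~\cite{Z} applies when there are finitely many close packings and a Peierls condition holds, see He~\cite{He} and, for one species, Jauslin and Lebowitz~\cite{JL}. Cubes violate this assumption, since whole columns of a tiling can slide. Hadas and Peled~\cite{HP} overcame sliding for the one-component gas of $2\times 2$ squares and proved columnar order. Their proof uses reflection positivity, which is special to sidelength two.

We prove that the Dijkstra--Frenkel mixture has a first-order demixing transition in every dimension $d\geq 3$, for every small sidelength $a\geq 2$ and all sufficiently large sidelengths $L$ (Theorem~\ref{thm:main}). The heuristic picture is simple. Let the small cubes have activity $\zeta$. After they are integrated out, the region covered by large cubes carries a surface energy of order $\zeta$ per unit area, hence of order $\zeta L^{d-1}$ per exposed face. The large cubes thus form a sticky gas at low temperature and should condense.

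A surface \emph{energy} does not by itself give a surface \emph{tension}, however. The dense phase has many competing structures, and a finite droplet could conceivably adopt a structure of high entropy that does not extend to all of space. To exclude this we must be able to fit any two dense packings together at a cost that is small compared with the surface energy. We do so by shifting columns of cubes with the help of thin gaps. A gap is expensive, but it may be placed anywhere along an exponentially long column, and the entropy of its position repays nearly all of its energy. For this to work we need to know that no other defect is appreciably more frequent than a gap.

In Section~\ref{sec:model} we state the result and integrate out the small cubes. In Section~\ref{sec:entropy} we show that a gap is the cheapest way of departing from a tiling (Lemma~\ref{lem:defect}) and deduce a bound on partition functions in boxes (Theorem~\ref{thm:box}). Section~\ref{sec:gluing} contains the gluing construction. It yields a bound on partition functions in domains of arbitrary shape, with the exact pressure and a small boundary term (Theorem~\ref{thm:domain}). In Section~\ref{sec:transition} we combine these bounds in a contour estimate that compares three values of the chemical potential (Proposition~\ref{prop:contour}) and conclude by convexity.

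\section{The model}\label{sec:model}

\subsection{Partition function. Main result}

Fix integers $d\geq 3$ and $L>a\geq 2$. A \emph{small cube} is a translate of $\{0,\ldots,a-1\}^d$ in $\Z^d$, and a \emph{large cube} is a set $Q_x=x+\{0,\ldots,L-1\}^d$ with \emph{corner} $x\in\Z^d$. For finite $\Lambda\subset\Z^d$ let
$$
 \Xi_\Lambda(\zeta,z):=\sum \zeta^{\#\text{small cubes}}\, z^{\#\text{large cubes}},
$$
where the sum is over collections of pairwise disjoint small and large cubes in $\Lambda$. The pressure is $p(\zeta,z):=\lim |\Lambda|^{-1}\log\Xi_\Lambda(\zeta,z)$, with the limit taken along cubes. Write $\Xi^0_\Lambda:=\Xi_\Lambda(\zeta,0)$ and $p_0:=p(\zeta,0)$. For a shift-invariant measure $\mu$, let $\sigma(\mu)$ be the probability that a large cube covers the origin and $\rho(\mu)$ the expected number of small cubes per site.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,\frac12)$ there exists $\Theta=\Theta(d,a,\eta)$ such that whenever
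\begin{equation}\label{eq:range}
 \Theta\,\frac{\log L}{L^{d-2}}\leq \zeta\leq \frac1\Theta,
\end{equation}
there is an activity $z_c$ with $|\log z_c-L^dp_0|\leq \exp(-\zeta L^{d-1}/2)$ and the following properties.
\begin{enumerate}
\item[(a)] The map $\log z\mapsto L^d p(\zeta,z)$ has left derivative at most $\eta$ and right derivative at least $1-\eta$ at $\log z_c$.
\item[(b)] At $(\zeta,z_c)$ there are shift-invariant Gibbs measures $\mu_0,\mu_1$ with
$$
 \sigma(\mu_0)\leq\eta,\quad \rho(\mu_0)\geq(1-3\eta)\zeta,\qquad
 \sigma(\mu_1)\geq1-\eta,\quad \rho(\mu_1)\leq\eta\zeta.
$$
\item[(c)] For no $z>0$ is there an ergodic Gibbs measure $\mu$ at $(\zeta,z)$ with $\eta<\sigma(\mu)<1-\eta$.
\end{enumerate}
\end{theorem}

\noindent Thus each phase is rich in one species and poor in the other, and intermediate packing fractions are realized only by phase separation. For fixed small $\zeta$, condition~\eqref{eq:range} holds for all large $L$.

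Throughout, $c$ and $C$ are positive constants that depend only on $d$ and $a$ and may change from line to line. It is enough to treat $\eta$ small in terms of $d$ and $a$. We then take $\Theta$ large. With
$$
 \gamma:=\log(1+\zeta),\qquad K:=\gamma L^{d-1},
$$
we may therefore assume that $L$ is as large as we wish and that
\begin{equation}\label{eq:standing}
 \gamma\leq\eta,\qquad L\log L\leq \eta K.
\end{equation}
Distances refer to the maximum norm. Edges are nearest-neighbor edges, and $\partial A$ is the set of edges that join $A$ to its complement. Given $Y\subset \Z^d$, an edge is \emph{broken} if exactly one of its endpoints is in $Y$. We write $P_A(Y)$ for the number of broken edges with both endpoints in $A$, and $v_A(Y):=\min(|A\cap Y|,|A\setminus Y|)$. For boxes $B$ whose sidelengths differ by a factor of at most $8$ we have the standard relative isoperimetric inequality (compare~\cite{BL})
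\begin{equation}\label{eq:iso}
 P_B(Y)\geq c\, v_B(Y)^{1-1/d}.
\end{equation}

\subsection{Depletion energy}

The cluster expansion~\cite{KP} for the small cubes alone gives $\log\Xi^0_V=\sum_{S\subset V}\Phi(S)$, where $\Phi(S)$ collects the clusters whose union is $S$. The function $\Phi$ is shift-invariant and vanishes unless $S$ is a finite connected union of small cubes. It equals $\gamma$ on single small cubes, and
\begin{equation}\label{eq:KP}
 \sum_{S\ni 0,\ |S|>a^d}|\Phi(S)|\,\e^{|S|}\leq C\gamma^2,\qquad p_0=\sum_{S\ni0}\frac{\Phi(S)}{|S|}.
\end{equation}
For $Y\subset\Z^d$ set
$$
 g_S(Y):=\frac{|S\setminus Y|}{|S|}-\ind_{\{S\cap Y=\varnothing\}}\in[0,1].
$$
For connected $S$, this is non-zero if and only if $S$ contains a broken edge. Define the energy in a finite set $A$, its leading part, and the cost of a finite hole $V$ by
$$
 H_A(Y):=\sum_{S\subset A}\Phi(S)g_S(Y),\qquad
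 b_A(Y):=\sum_{\substack{S\subset A\\ \text{small cube}}}g_S(Y),\qquad
 E(V):=p_0|V|-\log\Xi^0_V.
$$
Notice that $E(V\cup V')\leq E(V)+E(V')$ for disjoint $V,V'$. A \emph{slab} of thickness $k\in\{1,\ldots,L-1\}$ is a box with one side $k$ and $d-1$ sides $L$. Let $E_k$ be its cost, let $K_*:=\min_kE_k$, and let $k_*$ be a minimizer.

\begin{lemma}\label{lem:energy}
Let $B$ be a box with sides at least $a$ and let $Y\subset \Z^d$.
\begin{enumerate}
\item[(a)] $b_B(Y)\geq cP_B(Y)$ and $|H_B(Y)-\gamma b_B(Y)|\leq C\gamma^2P_B(Y)$.
\item[(b)] $H_B(Y)\geq\sum_j\bigl(H_{A_j}(Y)-C\gamma^2|\partial A_j|\bigr)$ for disjoint sets $A_j\subset B$.
\item[(c)] $|H_B(Y)-E(B\setminus Y)|\leq C|\partial B|$.
\item[(d)] $|K_*-K|\leq C\gamma K$, and $E_k\leq K_*+C\gamma K$ for $k\leq k_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every broken edge in $B$ lies in a small cube $S\subset B$, and then $g_S\geq a^{-d}$. Together with~\eqref{eq:KP} this gives (a).

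For (b), consider the sets $S\subset B$ that are contained in no $A_j$. Among those that are not single small cubes, the ones that meet some $A_j$ contain an edge of $\partial A_j$ and are accounted for by the error term. The others contribute at least $-C\gamma^2$ per broken edge in $B\setminus\bigcup_jA_j$, which is outweighed by the small cubes containing those edges.

Parts (c) and (d) follow from~\eqref{eq:KP} and the identity
\begin{equation}\label{eq:hole}
 E(V)=\sum_S\Phi(S)\Bigl(\frac{|S\cap V|}{|S|}-\ind_{\{S\subset V\}}\Bigr).
\end{equation}
Indeed, for $V=B\setminus Y$ the terms with $S\subset B$ add up to $H_B(Y)$. For a slab we obtain
$$
 \bigl|E_k-\gamma\bigl(kL^{d-1}-(k-a+1)_+(L-a+1)^{d-1}\bigr)\bigr|\leq C\gamma K,
$$
and the factor of $\gamma$ is increasing in $k$ and equals $L^{d-1}$ at $k=1$.
\end{proof}

\subsection{Effective activity. Equilibrium measures}

A \emph{packing} is a set $\omega\subset\Z^d$ such that the cubes $Q_x$, $x\in\omega$, are disjoint. We denote their union by $Y=Y(\omega)$. Sites in $Y$ are \emph{covered}, the others \emph{vacant}. A \emph{gap} is a connected component of $\Z^d\setminus Y$ that is a slab. The \emph{pattern} of $\omega$ on $A$ consists of the cubes that meet $A$, and $\Omega_A$ is the set of possible patterns.

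We absorb the pressure of the small cubes into an effective activity, as is done for colloids in~\cite{JT} and for hierarchical cubes in~\cite{J}:
$$
 \widehat z:=z\,\e^{-L^dp_0},\qquad h:=L^{-d}\log\widehat z.
$$
Summing over the small cubes gives a packing $\omega$ in $\Lambda$ the weight
$$
 z^{|\omega|}\,\Xi^0_{\Lambda\setminus Y}=\exp\bigl(p_0|\Lambda|+h|Y|-E(\Lambda\setminus Y)\bigr).
$$
Boundary terms do not affect the pressure, so Lemma~\ref{lem:energy}(c) yields $p(\zeta,z)=p_0+\psi(h)$ with
$$
 \psi(h):=\lim_{\Lambda\nearrow\Z^d}\frac{\log Z_\Lambda(h)}{|\Lambda|},\qquad
 Z_\Lambda(h):=\sum_{\omega\in\Omega_\Lambda}\e^{h|Y\cap\Lambda|-H_\Lambda(Y)}.
$$

We recall some standard facts~\cite[Chapters 3 and 4]{Ruelle}. For a shift-invariant probability measure $\nu$ on packings, let $s(\nu)$ be the entropy per site and $u(\nu):=\sum_{S\ni0}\Phi(S)\,\E_\nu[g_S]/|S|$ the energy per site. Then
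\begin{equation}\label{eq:variational}
 \psi(h)=\max_\nu\bigl(s(\nu)-u(\nu)+h\sigma(\nu)\bigr).
\end{equation}
Maximizers are called \emph{equilibrium measures}, and their packing fractions $\sigma(\nu)$ form the subdifferential $\partial\psi(h)$ of the convex function $\psi$. The analogous statements hold for the two-species model, whose equilibrium measures are exactly its shift-invariant Gibbs measures.

The pattern on a finite set $A$ has Shannon entropy at least $s(\nu)|A|$. To see this, reveal the patterns on the single sites of $A$ in lexicographic order; each contributes at least its conditional entropy given the whole lexicographic past, which is $s(\nu)$. We also use Gibbs' inequality: for a probability measure on a finite set and a function $F$ on that set,
\begin{equation}\label{eq:gibbs}
 \text{entropy}+\E[F]\leq\log\sum\e^F.
\end{equation}

\section{Defects. Entropy bound}\label{sec:entropy}

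\begin{theorem}\label{thm:box}
There is a constant $\kappa=\kappa(d,a)>0$ such that with $\delta:=L^\kappa\e^{-K_*}$, every box $B$ whose sides are at least $L^2$ and differ by a factor of at most $8$ satisfies
\begin{multline*}
 \sum_{\omega\in\Omega_B}\exp\Bigl(-H_B(Y)+L^{-d}P_B(Y)+c\gamma\bigl(v_B(Y)-L^dP_B(Y)\bigr)_+^{1-1/d}\Bigr)\\
 \leq\exp\bigl(2\delta|B|+C|\partial B|L^{1-d}\log L\bigr).
\end{multline*}
\end{theorem}

\noindent Up to a power of $L$, the bulk term $\delta$ is the Boltzmann factor of the cheapest gap. This precision is needed in Section~\ref{sec:gluing}. The last term on the left shows that a macroscopic interface costs an amount of order $\gamma$ per unit area.

The proof rests on a geometric lemma. The \emph{level} of a site $x$ is $x_1+\cdots+x_d$. Let $\prec$ order the sites by level, with ties broken lexicographically. The corner of a cube is its first site in this order. Set $c_0:=1/(10d)$ and $m:=ML$, with $M=M(d,a)$ a large integer chosen below. Given $q\in\Z^d$, let $N\subset N'\subset N^+$ be the sets of sites within distance $5dL$, $m/2$, and $m$ of $q$.

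\begin{lemma}\label{lem:defect}
Let $\omega,\omega'$ be packings, with covered sets $Y,Y'$, that agree at all $x\prec q$ and differ at $q$.
\begin{enumerate}
\item[(a)] $P_N(Y)+P_N(Y')\geq L^{d-1}$.
\item[(b)] If $P_{N^+}(Y')=0$, then $Q_q$ contains a gap of $\omega$ or $b_{N^+}(Y)\geq(1+c_0/2)L^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an axis-parallel line \emph{marked} if it contains an edge in $N$ that is broken for $Y$ or for $Y'$. We begin with an observation.
\begin{itemize}
\item[($*$)] Let $x$ be within distance $2L$ of $q$ and covered by $Q_y$ in one of the packings. If the line through $x$ in direction $i$ is unmarked, then the other packing covers $x$ by a cube $Q_{y'}$ with $y'_i=y_i$.
\end{itemize}
Indeed, go $2dL+1$ steps backwards along the line. We stay in $N$ and reach a site of lower level than $q$. The first packing covers the whole segment. The cube that covers the final site belongs to both packings, so the second packing covers the segment too. Consecutive cubes along a covered segment abut, hence $y_i\equiv y_i'$ modulo $L$, and $y_i=y_i'$.

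By ($*$), if $w\in\omega\triangle\omega'$ and $Q_w$ lies within distance $2L$ of $q$, then every site of $Q_w$ is on a marked line. Taking $w=q$ we find at least $L^{d-1}$ marked lines, which proves (a). We prove (b) in four steps.

\emph{Step 1: From lines to energy.} For $v\notin Y$, let $\beta_i(v)$ be the proportion of segments that meet $Y$ among the $a$ segments of $a$ sites in direction $i$ that contain $v$. The proportion of small cubes containing $v$ that meet $Y$ is at least $\max_i\beta_i(v)$. If $\beta_i(v)$ and $\beta_j(v)$ are positive for $i\neq j$, then $v$ is within distance $a$ of two perpendicular faces of cubes of $\omega$. There are at most $C_ML^{d-2}$ such sites in $N'$, where $C_M$ depends on $d,a,M$. Therefore
\begin{equation}\label{eq:lines}
 b_{N^+}(Y)\geq\sum_{i=1}^d\sum_{v\in N'\setminus Y}\beta_i(v)-dC_ML^{d-2}.
\end{equation}
A run of $k\geq1$ vacant sites between two covered sites contributes $\min(k,a-1)\geq1$ to the sum. A run of at least $a$ vacant sites followed by a covered site contributes at least $(a-1)/2\geq1/2$.

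\emph{Step 2: Suppose that $Y'\cap N^+=\varnothing$.} Then $q\in\omega$, and all sites of $N^+$ of lower level than $q$ are vacant in $\omega$. Each of the $dL^{d-1}$ lines through $Q_q$ contributes at least $1/2$ to~\eqref{eq:lines}, and (b) follows because $d\geq3$.

From now on $N^+\subset Y'$. Then $q\in\omega'\setminus\omega$, since otherwise $q$ would be covered both by $Q_q$ and by an earlier cube common to the two packings.

\emph{Step 3: Suppose that more than $(1+c_0)L^{d-1}$ lines are marked.} We may assume $b_{N^+}(Y)\leq2L^{d-1}$. The set $Y$ contains all sites of $N^+$ of lower level than $q$, which make up at least a third of $N^+$. For large $M$, Lemma~\ref{lem:energy}(a) and~\eqref{eq:iso} thus give $|N^+\setminus Y|\leq CL^d$, with $C$ independent of $M$. Every marked line has a vacant site in $N$. The maximal vacant run through that site either lies in $N'$ or has at least $m/4$ sites in $N'$. The second case occurs for at most $4dCL^{d-1}/M$ lines, and we fix $M$ so large that this is at most $c_0L^{d-1}/4$. Now (b) follows from~\eqref{eq:lines}.

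\emph{Step 4: Suppose that at most $(1+c_0)L^{d-1}$ lines are marked.} Counting incidences, at least $(1-c_0)L^d$ sites of $Q_q$ lie on exactly one marked line. By ($*$), such a site is covered in $\omega$ by a cube $Q_y$ with $y=q+ke_i$ for some $i$ and some $0<|k|<L$. We have $k>0$, because cubes of $\omega$ earlier than $q$ belong to $\omega'$ and miss $Q_q$. Any two cubes of this form overlap, so $y$ is unique and $k\leq c_0L$.

By ($*$), all $L^{d-1}$ lines through $Q_q$ in direction $i$ are marked. This leaves at most $c_0L^{d-1}$ other marked lines. Let $G$ be the slab $Q_q\setminus Q_y$, and let $w\in\omega\triangle\omega'$ be such that $Q_w$ meets $G$ or contains a neighbor of $G$. Every site of $Q_w$ is on a marked line, so a proportion at least $1-c_0$ of them is on lines through $Q_q$ in direction $i$. Hence $|w_j-q_j|\leq c_0L$ for $j\neq i$. The level of $w$ is at least that of $q$, so $q_i-L/10\leq w_i\leq q_i+k$. Thus $Q_w$ meets both $Q_q$ and $Q_y$, which forces $w\in\{q,y\}$.

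Consequently, apart from $Q_q$ and $Q_y$, the two packings have the same cubes on $G$ and its neighbors. So $G$ is vacant in $\omega$ and all its outer neighbors are covered, i.e., $G$ is a gap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
We compare Boltzmann weights with the probabilities assigned by a sequential prediction scheme, a standard device in data compression. Scan the possible corners of cubes meeting $B$ in the order $\prec$. A site $q$ is \emph{inner} if all sites within distance $2m$ of it are in $B$. A \emph{continuation} at $q$ is a packing that agrees with $\omega$ at all $x\prec q$.

At an inner site $q$ we predict $q\in\omega$ if some continuation with $P_N<L^{d-1}/2$ contains $q$, and we predict $q\notin\omega$ otherwise. By Lemma~\ref{lem:defect}(a), all continuations with $P_N<L^{d-1}/2$ agree with the prediction. Call $q$ a \emph{miss} if the prediction is wrong. At a miss we have $P_N(Y)\geq L^{d-1}/2$. Therefore a family of misses with mutual distances larger than $2m$ has at most $2L^{1-d}P_B(Y)$ elements.

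A site is \emph{noisy} if it is not inner or is within distance $2m$ of an earlier miss. Any other site is \emph{quiet} if it has a continuation with $P_{N^+}=0$, and \emph{alert} otherwise. These notions depend only on the past. Set $\eps:=L^{-2d}$ and define a probability measure $\P$ on sets of corners site by site: a noisy site is a corner with probability $\eps$, an alert site is a miss with probability $\eps$, and a quiet site is a miss with probability $\delta$. Note that $\delta\leq1/2$ by Lemma~\ref{lem:energy}(d) and~\eqref{eq:standing}.

Fix $\omega\in\Omega_B$ and abbreviate $J:=P_B(Y)+|\partial B|$. Every noisy inner site is within distance $4m$ of a maximal separated family of misses, and misses at sites that are not noisy are separated. Hence the number of corners at noisy sites plus the number of misses at alert sites is at most $CL^{1-d}J$. Every noisy inner site and every alert site is within distance $3m$ of a broken edge in $B$, so there are at most $CL^dJ$ noisy or alert sites. With $n$ the number of misses at quiet sites, we get
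\begin{equation}\label{eq:code}
 -\log\P(\omega)\leq n\log(1/\delta)+2\delta|B|+C_1JL^{1-d}\log L,
\end{equation}
where $C_1=C_1(d,a)$ does not depend on $\kappa$.

Lemma~\ref{lem:defect}(b) applies at each of these $n$ misses, and their neighborhoods $N^+$ are disjoint. Let $n_1$ of them have a gap in $Q_q$, choose one such gap for each, and let $\overline Y$ be the union of $Y$ and the chosen gaps. By~\eqref{eq:hole}, filling a gap $G$ lowers $H_B$ by $E(G)$, up to the terms with $S\not\subset B$. By~\eqref{eq:KP} those add up to at most $CL^d\e^{-L}\leq 1$. Thus
$$
 H_B(Y)\geq n_1(K_*-1)+H_B(\overline Y).
$$
The other $n-n_1$ misses give $b_B(\overline Y)\geq(1+c_0/2)(n-n_1)L^{d-1}$. Since $\log(1/\delta)\leq(1+C\gamma)K$, Lemma~\ref{lem:energy}(a) yields
$$
 H_B(\overline Y)\geq(1-C\gamma)\gamma\, b_B(\overline Y)\geq(n-n_1)\log(1/\delta)+c\gamma P_B(\overline Y).
$$
In addition $P_B(Y)\leq P_B(\overline Y)+2dL^{d-1}n_1$. Choose $\kappa:=2dC_1+2$. Then~\eqref{eq:code} and~\eqref{eq:standing} give
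$$
 H_B(Y)+\log\P(\omega)\geq n_1+c\gamma P_B(\overline Y)-2\delta|B|-C_1|\partial B|L^{1-d}\log L.
$$
Finally $L^{-d}P_B(Y)\leq n_1+\frac c2\gamma P_B(\overline Y)$ and $v_B(\overline Y)\geq v_B(Y)-L^dP_B(Y)$. We apply~\eqref{eq:iso} to $\overline Y$ and conclude with $\sum_\omega\P(\omega)\leq1$.
\end{proof}

\begin{cor}\label{cor:apriori}
We have $h_+\leq\psi(h)\leq h_+ +2\delta$, where $h_+=\max(h,0)$. Every equilibrium measure has on average at most $2L^d\delta$ broken edges per site. Every $\sigma\in[\eta,1-\eta]$ belongs to $\partial\psi(h)$ for some $h$, and any such $h$ satisfies $|h|\leq2\delta/\eta$.
\end{cor}

\begin{proof}
The empty packing and a tiling give $\psi(h)\geq h_+$. If $\nu$ has $\varrho$ broken edges per site, then Theorem~\ref{thm:box} and~\eqref{eq:gibbs} give $s(\nu)-u(\nu)+L^{-d}\varrho\leq2\delta$. For an equilibrium measure, $s(\nu)-u(\nu)=\psi(h)-h\sigma(\nu)\geq\psi(h)-h_+\geq0$. This proves the first two claims. For $\sigma\in[\eta,1-\eta]$, the function $\psi(h)-h\sigma$ is at least $\eta|h|$ and its value at $0$ is at most $2\delta$. The last claim follows.
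\end{proof}

\section{Gluing. Domains of arbitrary shape}\label{sec:gluing}

Fix $h_0\leq h_1$ with
$$
 \eta\in\partial\psi(h_0),\qquad 1-\eta\in\partial\psi(h_1).
$$
Our eventual goal is $h_0=h_1$. The index $\alpha=0$ refers to the dilute phase and $\alpha=1$ to the dense phase. We introduce two lengths,
$$
 \ell:=8\lceil L^{-2d}/\delta\rceil,\qquad D:=\lfloor L^{-3d}\ell\rfloor.
$$
By~\eqref{eq:standing} and Lemma~\ref{lem:energy}(d), both exceed any fixed power of $L$. By Corollary~\ref{cor:apriori}, bulk terms are negligible on these scales:
\begin{equation}\label{eq:bulk}
 \bigl(\delta+|h|+\psi(h)\bigr)\ell\leq \frac{\eta\gamma}{2L}\qquad(h_0\leq h\leq h_1).
\end{equation}

A \emph{grid} is a product of $d$ partitions of $\Z$ into intervals with lengths in $[\ell/4,\ell]$. For a finite union $A$ of cells of a grid, the \emph{depth} of $x\in A$ is its distance from $\Z^d\setminus A$. Let $A^\circ$ be the set of sites of depth at least $D$ and $W_A$ the set of sites with depth in $[D,D+a]$. Then $|W_A|+|\partial A^\circ|\leq C|\partial A|$ and $|A\setminus A^\circ|\leq CD|\partial A|$. We impose the boundary condition $\alpha$ softly, through the penalty
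$$
 R^\alpha_A(Y):=|\{x\in W_A:\ \ind_Y(x)\neq\alpha\}|+D\,P_{W_A}(Y).
$$
With a constant $C_2=C_2(d,a)$ fixed in the proof of Lemma~\ref{lem:glue}, set
$$
 Z^\alpha_A:=\sum_{\omega\in\Omega_{A^\circ}}\exp\Bigl(h_\alpha|Y\cap A^\circ|-H_{A^\circ}(Y)-C_2\gamma R^\alpha_A(Y)\Bigr).
$$

\begin{theorem}\label{thm:domain}
Let $\Lambda$ be a cube and $A\subset\Lambda$, both unions of cells of the same grid. Then for $\alpha\in\{0,1\}$,
$$
 \log Z^\alpha_A\leq\psi(h_\alpha)|A|+C\eta\gamma|\partial A|+o(|\Lambda|)
$$
as $|\Lambda|\to\infty$, uniformly in $A$ and in the grid.
\end{theorem}

\noindent The idea is to fill the complement of $A$ with a sample of an equilibrium measure and glue it to the pattern in $A$. The next two lemmas provide the filling and the gluing.

\begin{lemma}\label{lem:lower}
We have $\log Z^\alpha_A\geq\psi(h_\alpha)|A|-C\eta\gamma|\partial A|$.
\end{lemma}

\begin{proof}
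Let $\nu$ be an equilibrium measure at $h_\alpha$ with $|\sigma(\nu)-\alpha|=\eta$. We apply~\eqref{eq:gibbs} to the law of the pattern on $A^\circ$. Its entropy is at least $s(\nu)|A^\circ|$. Small cubes contribute non-negative terms to the energy, so~\eqref{eq:KP} gives $\E_\nu[H_{A^\circ}]\leq u(\nu)|A^\circ|+C\gamma^2|\partial A|$. By Corollary~\ref{cor:apriori},
$$
 \E_\nu[R^\alpha_A]\leq C(\eta+DL^d\delta)|\partial A|\leq C\eta|\partial A|.
$$
Thus $\log Z_A^\alpha\geq\psi(h_\alpha)|A^\circ|-C\eta\gamma|\partial A|$, and~\eqref{eq:bulk} allows us to replace $|A^\circ|$ with $|A|$.
\end{proof}

\begin{lemma}\label{lem:glue}
In the setting of Theorem~\ref{thm:domain}, let $A':=\Lambda\setminus A$. Then
$$
 Z^\alpha_A\,Z^\alpha_{A'}\leq Z_\Lambda(h_\alpha)\exp\bigl(C\eta\gamma|\partial A|+C|\partial\Lambda|\bigr).
$$
\end{lemma}

\begin{proof}
Put $\Sigma:=|\partial A|+|\partial A'|\leq2|\partial A|+|\partial\Lambda|$ and call $\Lambda\setminus(A^\circ\cup A'^\circ)$ the \emph{collar}. Take patterns on $A^\circ$ and $A'^\circ$. Their union is a packing in $\Lambda$, with covered set $Y$. We shall add cubes inside the collar only, so the two patterns can be read off from the result.

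\emph{Step 1: Prisms.} Let $T$ be a cell of $A$ that shares a face with a cell $T'\not\subset A$. The \emph{window} $F$ of this face consists of the sites of $T$ that are at distance exactly $D$ from $T'$ and at distance at least $2D$ from the other cells sharing a face with $T$. For $\alpha=1$, extend each cube that meets $F$ up to the face by a prism with the same cross-section. Do this for all such faces, and likewise for $A'$. For $\alpha=0$ there are no prisms.

Each prism lies in the collar and has length in $[D-L,D)$. Prisms of different windows are disjoint because of the margin $2D$. A cube of the pattern that met a prism would cross the hyperplane of the window and overlap the extended cube there. So all cubes and prisms are disjoint. Let $Y^*$ be their union.

\emph{Step 2: The energy of $Y^*$.} We count the edges in $\Lambda$ that are broken for $Y^*$ and have an endpoint in the collar. Each lies on the surface of a prism or of a cube that contains a site of depth $D$.

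The sites of depth $D$ outside the windows are covered by $C\Sigma/\ell^{d-1}$ boxes with sides $1,2D,\ell,\ldots,\ell$. The cubes that meet one such box have total surface at most $CD\ell^{d-2}$. The rim of a window meets at most $C(\ell/L)^{d-2}$ cubes, and together with their prisms they also have surface at most $CD\ell^{d-2}$. These contributions add up to at most $C\Sigma D/\ell\leq\eta\Sigma$.

The remaining cubes have their cross-section in the interior of a window $F$. For $\alpha=0$ their surface is at most $2d|Y\cap F|$. For $\alpha=1$, the part of $Y^*$ between $F$ and its face is exactly the cylinder over $Y\cap F$. It has at most $DP_F(Y)$ broken edges parallel to the face. A perpendicular edge in $\Lambda$ can be broken only if it crosses the face and the corresponding site of the opposite window is vacant.

Altogether we have counted at most $\eta\Sigma+C(R^\alpha_A(Y)+R^\alpha_{A'}(Y))$ edges. Now let $S\subset\Lambda$ be connected, contained in neither $A^\circ$ nor $A'^\circ$, and such that $g_S(Y^*)\neq0$. If $S$ is a small cube, it contains one of the counted edges or a broken edge in $W_A$ or $W_{A'}$. Any other $S$ contains one of the counted edges or an edge of $\partial A^\circ\cup\partial A'^\circ$. Hence, for a suitable $C_2$,
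\begin{equation}\label{eq:star}
 H_\Lambda(Y^*)\leq H_{A^\circ}(Y)+H_{A'^\circ}(Y)+C_2\gamma\bigl(R^\alpha_A(Y)+R^\alpha_{A'}(Y)\bigr)+C\eta\gamma\Sigma.
\end{equation}

\emph{Step 3: Filling the prisms.} Write the length of a prism as $nL+k$ with $0\leq k<L$; then $n\geq D/(2L)$. Split $k$ into $j\leq L$ parts equal to $k_*$, except possibly for one smaller part. Fill the prism with a column of $n$ cubes and $j$ vacant slabs of these thicknesses, placing the slabs directly in front of $j$ distinct cubes. There are at least $\binom nj\geq(n/L)^j$ ways of doing so.

By Lemma~\ref{lem:energy}(c) and the subadditivity of $E$, the energy of the resulting packing exceeds $H_\Lambda(Y^*)$ by at most $C|\partial\Lambda|$ plus the sum of the costs of all slabs. By Lemma~\ref{lem:energy}(d) and the definition of $D$, summing over the fillings of one prism gives a factor of at least
\begin{equation}\label{eq:column}
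 \Bigl(\frac{D\,\e^{-K_*}}{2L^2}\Bigr)^j\e^{-C\gamma K}\geq\e^{-CL\log L-C\gamma K}\geq\e^{-C\eta K}.
\end{equation}
There are at most $\Sigma/L^{d-1}$ prisms, so the product of these factors is at least $\e^{-C\eta\gamma\Sigma}$. By~\eqref{eq:bulk}, the term $h_\alpha|Y\cap\Lambda|$ receives at most $C\eta\gamma\Sigma$ in absolute value from the collar. We combine this with~\eqref{eq:star} and sum over the two patterns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Use Lemma~\ref{lem:glue}, Lemma~\ref{lem:lower} for $A'$, and $\log Z_\Lambda(h_\alpha)=\psi(h_\alpha)|\Lambda|+o(|\Lambda|)$.
\end{proof}

\section{Phase transition}\label{sec:transition}

\subsection{Contours. Labels}

Set $t:=\eta/10$ and $\tau:=\eta\gamma\ell^{d-1}$. Note that $\tau$ is as large as we wish. Partition $\Z^d$ into \emph{blocks}, the cubes $\ell x+\{0,\ldots,\ell-1\}^d$ with $x\in\Z^d$. Two blocks \emph{touch} if they are at distance one. For a block $B$ let $B^+$ be its $\ell/8$-neighborhood. We say that $B$ is \emph{good of type $\alpha$} if
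$$
 |\{x\in B^+:\ \ind_Y(x)\neq\alpha\}|\leq t\ell^d,\qquad P_{B^+}(Y)\leq L^{2d}\ell^{d-1},
$$
and \emph{bad} if this fails for both values of $\alpha$. Touching good blocks have the same type because $2t<4^{-d}$.

Let $\Lambda$ be a cube made of blocks and $\Omega'_\Lambda$ the set of packings whose cubes are at distance more than $3\ell$ from $\Z^d\setminus\Lambda$. For such packings, the two outer layers of blocks of $\Lambda$ and all blocks outside $\Lambda$ are good of type $0$. A \emph{contour} is a component of the set of bad blocks with respect to touching. Its \emph{size} is the side, in blocks, of the smallest cube containing it. Its \emph{hull} is its union with the finite nearest-neighbor components of its complement. A contour of size $k$ has at least $k$ blocks and its hull has at most $k^d$.

A block outside a hull that touches the hull also touches the contour, and is therefore good. The set of these blocks is connected, by Kesten's lemma on exterior boundaries, see~\cite{Timar}. So they have a common type, the \emph{exterior type} of the contour. It also follows that any other contour that meets or touches the hull lies inside it and has smaller size, and that two hulls that meet or touch are nested.

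For $n\in\N$ let $\Gamma_n$ be the set of blocks in contours of size at least $n$, and call the other contours \emph{small}. We label the blocks outside $\Gamma_n$ as follows. A block in a maximal hull of a small contour receives the exterior type of that contour. Any other block is good and receives its own type. By the preceding remarks, touching blocks outside $\Gamma_n$ have the same label, and those that touch $\Gamma_n$ are good with type equal to their label. Let $U_\alpha\subset\Lambda$ be the union of the blocks of $\Lambda$ with label $\alpha$.

\subsection{Contour estimate}

For $h\in[h_0,h_1]$ define
$$
 X_n:=\tau|\Gamma_n|+(h_1-h)\bigl(|Y\cap U_1|-(1-\eta)|U_1|\bigr)+(h-h_0)\bigl(\eta|U_0|-|Y\cap U_0|\bigr).
$$
The last two terms move the chemical potential in $U_\alpha$ from $h$ to $h_\alpha$, where Theorem~\ref{thm:domain} is available.

\begin{prop}\label{prop:contour}
For all $h\in[h_0,h_1]$ and $n\in\N$, as $|\Lambda|\to\infty$,
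$$
 \log\sum_{\omega\in\Omega'_\Lambda}\e^{h|Y|-H_\Lambda(Y)+X_n}\leq\bigl(\psi(h)+\ell^{-d}\e^{-\tau n}+o(1)\bigr)|\Lambda|.
$$
\end{prop}

\begin{proof}
We first sum over the packings with a given set $\Gamma_n=\Gamma$ and given labels. For an integer $r\in[\ell/4,3\ell/8]$, let $A_\alpha$ be the set of sites of $U_\alpha$ at distance more than $r$ from the blocks of $\Gamma$. It is a union of cells of the grid with breakpoints $0,\pm r$ modulo $\ell$, and $|\partial A_\alpha|\leq C\ell^{d-1}|\Gamma|+|\partial\Lambda|$.

The part of $W_{A_\alpha}$ near $\partial\Lambda$ is vacant and has label $0$, so it carries no penalty. The rest lies in good blocks of type $\alpha$ that touch $\Gamma$, and each site there belongs to $W_{A_\alpha}$ for at most $a+1$ values of $r$. Averaging over $r$, we see that every packing admits an $r$ with
\begin{equation}\label{eq:goodr}
 \gamma\sum_\alpha R^\alpha_{A_\alpha}(Y)\leq\frac{C\gamma|\Gamma|}{\ell}\bigl(t\ell^d+DL^{2d}\ell^{d-1}\bigr)\leq C\tau|\Gamma|.
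\end{equation}
At the price of a factor $\ell=\e^{o(|\Lambda|)}$ we fix $r$ and assume~\eqref{eq:goodr}.

The set $\Lambda\setminus(A_0^\circ\cup A_1^\circ)$ consists of a vacant layer along $\partial\Lambda$ and the $(r+D-1)$-neighborhood of the blocks of $\Gamma$. Select at least $2^{-d}|\Gamma|$ blocks of $\Gamma$ no two of which touch. Using the breakpoints $0$, $\pm\ell/8$, $\pm(r+D-1)$ modulo $\ell$, partition the neighborhood into the cubes $B^+$ of the selected blocks and at most $C|\Gamma|$ further boxes with sides in $[\ell/8,\ell]$. A packing is determined by its patterns on all these boxes and on $A_0^\circ$ and $A_1^\circ$. By Lemma~\ref{lem:energy}(b), splitting the energy accordingly costs at most $C\tau|\Gamma|+C|\partial\Lambda|$.

By Theorem~\ref{thm:box}, \eqref{eq:standing}, and~\eqref{eq:bulk}, the sum of $\e^{-H}$ over the patterns on any one of the boxes is at most $\e^{C\tau}$. On a selected block we sum over bad patterns only. These satisfy $L^{-d}P_{B^+}\geq L^d\ell^{d-1}$ or $v_{B^+}-L^dP_{B^+}\geq t\ell^d/2$. In both cases Theorem~\ref{thm:box} provides an additional factor
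$$
 \exp\bigl(-c\gamma\eta^{1-1/d}\ell^{d-1}\bigr)=\exp\bigl(-c\eta^{-1/d}\tau\bigr).
$$

Next, the choice of $h_0$ and $h_1$ gives $\psi(h_1)-\psi(h)\leq(1-\eta)(h_1-h)$ and $\psi(h_0)-\psi(h)\leq\eta(h_0-h)$. Together with~\eqref{eq:bulk} and $\psi\geq0$, this yields
\begin{align*}
 h|Y|+X_n&\leq\sum_\alpha\Bigl(h_\alpha|Y\cap A_\alpha^\circ|+\bigl(\psi(h)-\psi(h_\alpha)\bigr)|U_\alpha|\Bigr)+C\tau|\Gamma|\\
 &\leq\psi(h)|\Lambda|+\sum_\alpha\Bigl(h_\alpha|Y\cap A_\alpha^\circ|-\psi(h_\alpha)|A_\alpha|\Bigr)+C\tau|\Gamma|.
\end{align*}
By~\eqref{eq:goodr} we may insert the penalties at a cost $C\tau|\Gamma|$, and then sum over the patterns on $A_\alpha^\circ$ with Theorem~\ref{thm:domain}. The total for given $\Gamma$ and labels is at most
$$
 \exp\Bigl(\psi(h)|\Lambda|-\bigl(c\eta^{-1/d}-C\bigr)\tau|\Gamma|+o(|\Lambda|)\Bigr),
$$
uniformly in $\Gamma$. We take $\eta$ so small that $c\eta^{-1/d}-C\geq3$.

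The labels are determined by those of the blocks touching $\Gamma$, which leaves at most $2^{3^d|\Gamma|}\leq\e^{\tau|\Gamma|}$ choices. At most $C^k$ possible contours with $k$ blocks contain a given block. Therefore
$$
 \sum_\Gamma\e^{-2\tau|\Gamma|}\leq\exp\Bigl(\frac{|\Lambda|}{\ell^d}\sum_{k\geq n}C^k\e^{-2\tau k}\Bigr)\leq\exp\Bigl(\frac{|\Lambda|}{\ell^d}\,\e^{-\tau n}\Bigr).\qedhere
$$
\end{proof}

\subsection{Jump of the packing fraction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\theta:=(h_1-h_0)\ell^d/\tau$. By~\eqref{eq:bulk} we have $0\leq\theta\leq1/L$. Let $\nu$ be an equilibrium measure at some $h\in[h_0,h_1]$. Sample a packing from $\nu$ and keep the cubes at distance more than $3\ell$ from $\Z^d\setminus\Lambda$. For the resulting random element of $\Omega'_\Lambda$, the entropy plus the expectation of $h|Y|-H_\Lambda(Y)$ equals $\psi(h)|\Lambda|+o(|\Lambda|)$. Proposition~\ref{prop:contour} and~\eqref{eq:gibbs} give, for every $n$,
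\begin{equation}\label{eq:EX}
 \frac{\ell^d}{|\Lambda|}\E[X_n]\leq\e^{-\tau n}+o(1).
\end{equation}
Since $X_n\geq\tau|\Gamma_n|-(h_1-h_0)|\Lambda|$, it follows that
\begin{equation}\label{eq:EG}
 \frac{\ell^d}{|\Lambda|}\E|\Gamma_n|\leq\theta+\e^{-\tau n}+o(1).
\end{equation}
The number of blocks that lie in $\Gamma_n$ or in the hull of a small contour is at most $\sum_{k\leq n}k^{d-1}|\Gamma_k|$. All other blocks are good with type equal to their label. Let $I_n$ be the number of sites $x\in\Lambda$ that lie in a block of $\Gamma_n$ or whose label differs from $\ind_Y(x)$. Then
\begin{equation}\label{eq:EI}
 \frac{\E[I_n]}{|\Lambda|}\leq t+n^d\theta+C\e^{-\tau}+o(1).
\end{equation}

(a) Suppose that $\theta>0$. Choose $h$ and $\nu$ with $\sigma(\nu)=1/2$, and let $n:=\lceil\theta^{-1/(2d)}\rceil$. Then $n^d\theta\leq2^dL^{-1/2}$, so $\E[I_n]\leq2t|\Lambda|$ for large $\Lambda$. We have $|U_1|\geq|Y|-I_n$ and $|U_0|\geq|\Lambda|-|Y|-I_n$, as well as
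$$
 |Y\cap U_1|-(1-\eta)|U_1|\geq\eta|U_1|-I_n,\qquad \eta|U_0|-|Y\cap U_0|\geq\eta|U_0|-I_n.
$$
Both right-hand sides have expectation at least $(\eta(\frac12-2t)-2t-o(1))|\Lambda|\geq\eta|\Lambda|/5$. Now~\eqref{eq:EX} gives $\eta\tau\theta/5\leq\e^{-\tau n}$, hence
$$
 \theta\leq\exp\bigl(-\theta^{-1/(2d)}\bigr).
$$
This is false for $0<\theta\leq1/L$ and $L$ large. Therefore $h_0=h_1=:h_c$, and $\partial\psi(h_c)$ contains $[\eta,1-\eta]$. Part (a) follows with $\log z_c:=L^d(p_0+h_c)$. The estimate on $z_c$ follows from $|h_c|\leq2\delta/\eta$ and Lemma~\ref{lem:energy}(d).

(b) By (a), the mixture has shift-invariant Gibbs measures at $(\zeta,z_c)$ with $\sigma(\mu_0)\leq\eta$ and $\sigma(\mu_1)\geq1-\eta$. By the Gibbs property, $\rho(\mu)/\zeta$ is the probability that no particle meets $\{0,\ldots,a-1\}^d$. This is at most $\eta$ under $\mu_1$. Under $\mu_0$ it is at least $1-\eta(1+a/L)^d-(2a)^d\zeta\geq1-3\eta$.

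(c) Let $\mu$ be an ergodic Gibbs measure with $\sigma(\mu)\in(\eta,1-\eta)$ and $\nu$ the law of its large cubes. Then $\mu$ is an equilibrium measure of the mixture. Applying~\eqref{eq:gibbs} to the small cubes given the large ones shows that $\nu$ is a maximizer in~\eqref{eq:variational}, necessarily at $h=h_c$. Tile $\Lambda$ by cubes $B$ made of $k^d$ blocks. A cube that contains no block of $\Gamma_n$ carries a single label, so $v_B(Y)$ is at most its contribution to $I_n$. From~\eqref{eq:EG} and~\eqref{eq:EI} with $\theta=0$ we obtain
$$
 \E_\nu[v_B(Y)]\leq\bigl(2t+k^d\e^{-\tau n}\bigr)|B|.
$$
Let $n\to\infty$ and then $k\to\infty$. The ergodic theorem gives $\min(\sigma(\nu),1-\sigma(\nu))\leq2t<\eta$, a contradiction.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} requires a large size ratio and does not reach the sidelengths $2$ and $6$ simulated in~\cite{DF}. It also leaves open the structure of the dense phase, about which the proof uses only the packing fraction and the density of broken edges. In view of~\cite{LC,HP} we expect this phase to have columnar order.

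The dimension enters mainly through~\eqref{eq:column}. Aligning a column may take of the order of $L$ gaps, each at a net cost of order $\log L$, and this has to be small compared with the energy $\zeta L^{d-1}$ of a face. This is the origin of the lower bound in~\eqref{eq:range}. For $d=2$ the comparison fails. An extension to squares along these lines appears to require the free energy of the gaps with its exact leading constant, in place of Theorem~\ref{thm:box}.

\end{document}
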